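\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Restriction estimates using an obstacle problem]{Restriction Estimates Using an Obstacle Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the restriction estimate for the paraboloid in $\R^n$ for all $p>2n/(n-1)$. This contains the range that X.~Wang obtained from multilinear Kakeya estimates. The full range is due to OpenAI, as a consequence of local smoothing. We keep the conservation law from that proof and replace its Monge--Amp\`ere equations and energy estimates by an elementary obstacle problem on a torus. No decoupling, incidence estimate or induction on scales is used.
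\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
For $n\ge2$ and a compactly supported integrable function $f$ on $\R^{n-1}$, write
\[
 Ef(x',x_n)=\int e^{i(x'\cdot\xi+x_n|\xi|^2)}f(\xi)\,d\xi .
\]
Stein's restriction conjecture for the paraboloid concerns the inequality
\begin{equation}\label{eq:main}
 \|Ef\|_{L^p(\R^n)}\le C_{n,p}\|f\|_{L^p(B^{n-1})}
\end{equation}
for $f$ supported in the unit ball $B^{n-1}$. Partial results came from the broad--narrow method \cite{BG}, polynomial partitioning \cite{Guth,HZ,GWZ} and the two-ends method \cite{WW}. For $n\ge5$, X.~Wang \cite[Theorem~1.1]{W1} proved \eqref{eq:main} when
\begin{equation}\label{eq:wang}
 p>\min_{2\le k\le\lfloor(n+2)/2\rfloor}\max\{p_b(n,k),p_N(n,k)\},
\end{equation}
where $d=(n^2+k^2+n-k)/(2n)$ and
\[
 p_b(n,k)=2+\frac{4(2d+n-5)}{(4n-5)(d-1)+(n-1)(n-3)},\qquad p_N(n,k)=2+\frac4{2n-k}.
\]
The purpose of this paper is to prove that theorem by a simpler argument, which turns out to give the whole conjectured range.

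\begin{theorem}\label{thm:main}
Let $n\ge2$. Then \eqref{eq:main} holds for every $p>2n/(n-1)$. In particular, for $n\ge5$ it holds in the range \eqref{eq:wang}.
\end{theorem}

The second assertion follows from the first, because $p_N(n,k)\ge 2n/(n-1)$ for $k\ge2$. Apart from textbook analysis, the only result that we use without proof is Tao's $\eps$-removal lemma, which is also the last step in \cite{W1}.

\subsection{Relation to other results}
The proof in \cite{W1} has two inductions on scales and three deep inputs: refined decoupling \cite{GIOW}, a two-ends hairbrush estimate \cite{WW,GWX} that rests on the planar Furstenberg set theorem, and Zahl's multilinear Kakeya theorem \cite{Zahl}. None of these is needed here.

The statement of Theorem~\ref{thm:main} is not new. It follows from OpenAI's proof of the local smoothing conjecture \cite{OAI}, which is the closest earlier work. Our description of that proof follows the exposition \cite{W2}. One attaches two auxiliary real variables to each spacetime coordinate and builds from the wave a positive, divergence-free tensor. Over each point of a three-dimensional base, one then solves a Dirichlet problem for a quaternionic Monge--Amp\`ere equation. The solutions define an energy. After a correction, and an estimate for the flux through the boundary, this energy satisfies a differential inequality on the base.

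We take three things from that proof: the auxiliary variables together with their quaternionic Hessian, the conservation law, and the use of potential theory on the base. In particular, Lemma~\ref{lem:sub} and its proof are the Schr\"odinger version of the construction in \cite[Section~2]{OAI} and \cite[Section~2.1]{W2}. What is new is that the conservation law is tested against a single function, the solution of an obstacle problem in all the variables at once (Proposition~\ref{prop:obstacle}). The little regularity that this function needs comes from translation invariance. As a result we need no existence theory for Monge--Amp\`ere equations, no energy and no boundary terms, and we do not pass through local smoothing or Bochner--Riesz estimates. We make no claim about local smoothing.

Several other ideas are classical. Quaternionic plurisubharmonic functions go back to Alesker \cite{Al}, and the Pfaffian calculus of Lemma~\ref{lem:pf} is that of Alesker and Verbitsky \cite{AV}. Our treatment of the obstacle problem is a flat version of arguments of Bedford and Taylor \cite{BT} and Berman \cite{Berman} for complex envelopes. The random translations in Section~\ref{sec:global} follow Stein \cite{Stein}; compare \cite{Bourgain}.

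\subsection{Notation and conventions}
Constants implicit in $\lesssim$ depend only on $n$, on fixed cutoff functions, and on any parameters shown as subscripts. We write $B_R$ for the ball of radius $R$ about the origin of $\R^n$. The Hessian $D^2U$ is extended to complex vectors bilinearly, and $|D^2U|$ is its operator norm. The letter $L\ge2$ denotes a large scale. A function on $\R^m$ is \emph{periodic} if it is invariant under $L\mathbb Z^m$, and $\T=\R^{3n}/L\mathbb Z^{3n}$.

Coordinates in $\R^n$ are numbered $0,\dots,n-1$. A point of $\R^{3n}$ is a triple $Z=(Z^0,Z^1,Z^2)$ of vectors in $\R^n$, and $Z_a=(Z_a^0,Z_a^1,Z_a^2)\in\R^3$. We also write
\[
 Z^0=\bx=(t,x)\in\R\times\R^{n-1},\qquad Z^1+iZ^2=(\tau,P)\in\C\times\C^{n-1},
\]
and $Z=(z,X)$, where $z=Z_0=(t,\tau)$ and $X=(Z_1,\dots,Z_{n-1})$.

\subsection{Strategy of the proof}
By duality, the main task is to bound $\int W|Ef|^2$ by a power of $\log R$ when $\|f\|_\infty\le1$ and $W\ge0$ is a weight on $B_R$ with $\|W\|_n=1$. We regard $\R^n$ as the subspace $Z^1=Z^2=0$ of $\R^{3n}$, take $L$ to be a power of $R$, and use two facts about a class of functions on $\R^{3n}$ that we call psh.
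\begin{itemize}
\item[(i)] \emph{Subharmonicity} (Lemma~\ref{lem:sub}). There is a density $\mu\ge0$ on $\R^{3n}$, which controls $|Ef|^2$ near $\R^n$, such that $\int U(z,X)\mu(z,X)\,dX$ is subharmonic in $z\in\R^3$ whenever $U$ is psh.
\item[(ii)] \emph{A barrier} (Proposition~\ref{prop:obstacle}). There is a periodic function $u\le0$ that lies below a smoothed copy of $-W$, vanishes at some point $Z^*=(z^*,X^*)$, and becomes psh when $CL^{-3}|Z|^2$ is added.
\end{itemize}
By (i), the function $J(z)=\int(-u)\mu\,dX\ge0$ is superharmonic up to an error $O(1/L)$. Its integral near the $t$-axis controls $\int W|Ef|^2$, and a Harnack inequality bounds this integral by $L\log L\,(J(z^*)+1/L)$. By periodicity we may place $z^*$ so far away that the wave has dispersed. There $\mu$ is dominated by a product of $n-1$ weights, each concentrated near a line in $\R^3$. The same Harnack inequality, applied to each factor, bounds $J(z^*)$ in terms of $u(Z^*)=0$.

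The barrier plays the part of the nonzero polynomial of low degree in Dvir's argument \cite{Dvir}. The count of coefficients is replaced by an integral identity for a Pfaffian. This Pfaffian has degree $n$, which is how the norm $\|W\|_n$, and hence the exponent $2n/(n-1)$, appears.

Section~\ref{sec:prelim} contains the tools, including (i). We prove (ii) in Section~\ref{sec:obstacle} and the theorem in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Plurisubharmonic functions}
With $I$ the $n\times n$ identity, consider the $3n\times2n$ matrices
\[
 M_1=\begin{pmatrix}iI&0\\ I&0\\0&I\end{pmatrix},\qquad
 M_2=\begin{pmatrix}0&iI\\0&-I\\ I&0\end{pmatrix}.
\]
For a real function $U$ on $\R^{3n}$, define the Hermitian $2n\times2n$ matrix
\[
 H(U)=M_1^*(D^2U)M_1+M_2^*(D^2U)M_2 .
\]
It is a complex form of the quaternionic Hessian, and it is an increasing function of $D^2U$. Multiplying out gives the following.
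\begin{itemize}
\item[(H1)] $M_1^*M_1+M_2^*M_2=3I_{2n}$. Hence $H(|Z|^2)=6I_{2n}$ and $H(U)\le3|D^2U|I_{2n}$.
\item[(H2)] The $2\times2$ principal submatrix of $H(U)$ with indices $a$ and $n+a$ is $(\Delta_{Z_a}U)I_2$. If $U$ depends only on $Z_a$, all other entries vanish.
\end{itemize}

\begin{definition}
A continuous real function $U$ on an open subset of $\R^{3n}$ is \emph{psh} if $\psi^*H(U)\psi$ is a nonnegative distribution for every $\psi\in\C^{2n}$.
\end{definition}

This condition is local. It is preserved by translations, averages, mollification, locally uniform limits and the addition of affine functions. By (H2) and mollification, a psh function is subharmonic in each variable $Z_a$ separately. The maximum of two psh functions is psh. Indeed, for smooth $U_1,U_2$, the Hessian of $k^{-1}\log(e^{kU_1}+e^{kU_2})$ dominates at each point a convex combination of $D^2U_1$ and $D^2U_2$. One lets $k\to\infty$ and then removes the smoothness by mollification.

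\begin{lemma}[Total mass]\label{lem:pf}
Let $u$ be a periodic function with Lipschitz gradient, let $\eps>0$, and put $U=u+\eps|Z|^2$. Then
\[
 \int_\T|\det H(U)|^{1/2}\ge(6\eps)^nL^{3n}.
\]
\end{lemma}
\begin{proof}
By mollification and dominated convergence we may assume that $u$ is smooth. With $\Sigma=\left(\begin{smallmatrix}0&-I\\ I&0\end{smallmatrix}\right)$ we have $\overline{M_1}=-M_2\Sigma$ and $\overline{M_2}=M_1\Sigma$. Therefore $H(U)=\Sigma^{\mathsf T}A(U)$, where
\[
 A(U)=M_1^{\mathsf T}(D^2U)M_2-M_2^{\mathsf T}(D^2U)M_1
\]
is antisymmetric. Thus $|\det H(U)|^{1/2}=|\Pf A(U)|$. In view of (H1), it suffices to show that $\Pf A(U)$ has mean value $\Pf A(\eps|Z|^2)$ on $\T$.

Let $\partial_{\ell j}$ be the derivative along the $j$th column of $M_\ell$. On functions with values in the exterior algebra on generators $\theta_1,\dots,\theta_{2n}$, let $d_\ell=\sum_j\theta_j\wedge\partial_{\ell j}$. These operators obey the graded Leibniz rule, and $d_1^2=0$. The form $\Omega=d_1d_2U$ equals $\sum_{j<k}A(U)_{jk}\,\theta_j\wedge\theta_k$, so $\Omega^n=n!\Pf A(U)\,\theta_1\wedge\dots\wedge\theta_{2n}$. If $\Omega_0=d_1d_2(\eps|Z|^2)$, then $d_1\Omega=d_1\Omega_0=0$, and hence
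\[
 \Omega^n-\Omega_0^n=d_1\Bigl(d_2u\wedge\sum_{k=0}^{n-1}\Omega^k\wedge\Omega_0^{n-1-k}\Bigr).
\]
The form in parentheses is periodic, so the right-hand side has mean zero.
\end{proof}

\subsection{Two standard estimates}
For a line $\Lambda\subset\R^3$ and $\sigma\ge1$, let
\[
 \omega_{\Lambda,\sigma}(z)=\sigma^{-2}\bigl(1+\dist(z,\Lambda)/\sigma\bigr)^{-3}.
\]
This weight is at most $1$ and has integral $O(1)$ over each plane perpendicular to $\Lambda$. Hence, for every ball in $\R^3$,
\begin{equation}\label{eq:omega}
 \int_{B(z',\rho)}\omega_{\Lambda,\sigma}\lesssim\min\{\rho,\rho^3\}.
\end{equation}

\begin{lemma}[Harnack inequality near a line]\label{lem:harnack}
Let $B=B(z^*,4L)\subset\R^3$. Let $J\ge0$ and $0\le m\le\kappa$ be continuous on $2B=B(z^*,8L)$, and suppose that $J-m$ is superharmonic there. Then, uniformly in $\Lambda$ and $\sigma$,
\[
 \int_BJ\,\omega_{\Lambda,\sigma}\lesssim L\log L\,\bigl(J(z^*)+\kappa\bigr).
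\]
\end{lemma}
\begin{proof}
Replacing $J$ by the larger function $J-m+\kappa$, we may assume that $m=\kappa=0$. By the Riesz decomposition,
\[
 J=h+\int\Gamma(\cdot,z')\,d\lambda(z'),
\]
where $h\ge0$ is harmonic, $\lambda\ge0$, and $\Gamma$ is the Green function of $2B$. For $z\in B$ and $z'\in2B$,
\[
 h(z)\lesssim h(z^*),\qquad \Gamma(z,z')\lesssim\Bigl(1+\frac L{|z-z'|}\Bigr)\Gamma(z^*,z').
\]
The first bound is the classical Harnack inequality, and so is the second when $|z'-z^*|\ge6L$. When $|z'-z^*|<6L$, use $\Gamma(z,z')\lesssim|z-z'|^{-1}$ and $\Gamma(z^*,z')\gtrsim1/L$. Finally, summing \eqref{eq:omega} over dyadic $\rho\lesssim L$ gives
\[
 \int_B\Bigl(1+\frac L{|z-z'|}\Bigr)\omega_{\Lambda,\sigma}(z)\,dz\lesssim L\log L .\qedhere
\]
\end{proof}

The second estimate is \cite[Theorem~1.2]{Tao}. See also \cite[Theorem~5.3]{Kim}, and \cite[Theorem~1.3]{Pinney} for a treatment of the paraboloid in extension form.

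\begin{lemma}[$\eps$-removal; Tao]\label{lem:removal}
Let $2<p_0<\infty$. Suppose that for every $\eta>0$ there is $C_\eta$ such that $\|Ef\|_{L^{p_0}(B_R)}\le C_\eta R^\eta\|f\|_{p_0}$ for all $R\ge2$ and all $f\in L^{p_0}(B^{n-1})$. Then \eqref{eq:main} holds for every $p>p_0$.
\end{lemma}

\subsection{The filtered wave}\label{sec:wave}
Fix $g\in C_c^\infty(\R^{n-1})$. For $\bx=(t,x)\in\R^n$, $(r,\zeta)\in\C\times\C^{n-1}$ and $v\in\R^{n-1}$, put
\[
 e_v=\exp\Bigl(i\bigl(x\cdot v-\tfrac12t|v|^2\bigr)-\tfrac12|\zeta-rv|^2\Bigr),\qquad
 F=(F_0,\dots,F_{n-1})=\int(1,v)\,e_v\,g(v)\,dv .
\]
The function $F$ and its derivatives decay rapidly in $(x,\zeta)$, locally uniformly in $(t,r)$. Let $\Theta(\bx,r,\zeta)$ be the point of $\R^{3n}$ with $Z^0=\bx$ and $(\tau,P)=(r^2,r\zeta)$. For a continuous function $U$ of polynomial growth on $\R^{3n}$, define
\[
 I_U(t,r^2)=\iint(U\circ\Theta)\,|F_0|^2\,dx\,d\zeta .
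\]
Both $\Theta$ and $F$ are even in $(r,\zeta)$, so this defines a continuous function $I_U(z)$ on $\R^3$.

\begin{lemma}[Subharmonicity; after OpenAI]\label{lem:sub}
If $U$ is psh on $\R^{3n}$ and has polynomial growth, then $I_U$ is subharmonic on $\R^3$.
\end{lemma}
\begin{proof}
After mollifying, we may assume that $U$ is smooth and that its derivatives have polynomial growth. Write $(r,\zeta)=w_1+iw_2$ with $w_\ell=(r_\ell,\zeta_\ell)\in\R\times\R^{n-1}$. Define a symmetric bilinear map on $\C^n$ by $\beta(w,w')=w_0w'+w_0'w$, where $w_0$ is the zeroth coordinate of $w$. In the real coordinates $(\bx,w_1,w_2)$,
\[
 \Theta=\bigl(\bx,\ \tfrac12\beta(w_1,w_1)-\tfrac12\beta(w_2,w_2),\ \beta(w_1,w_2)\bigr).
\]
For $\ell=1,2$, consider the complex vector field
\[
 V_\ell=\overline F\cdot\nabla_{w_\ell}+i\psi_\ell\cdot\nabla_{\bx},\qquad \psi_\ell=\beta(w_\ell,\overline F).
\]

\step{Step 1: conservation.}
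Fix $\ell$. We have $V_\ell=\sum_a\overline{F_a}D_a$, where the fields
\[
 D_0=\partial_{r_\ell}+i(2r_\ell\partial_t+\zeta_\ell\cdot\nabla_x),\qquad
 D_a=\partial_{\zeta_{\ell a}}+ir_\ell\partial_{x_a}\quad(a\ge1)
\]
have divergence zero. For $a\ge1$, direct differentiation gives
\begin{align*}
 D_0e_v&=0,&\overline{D_0}e_v&=2v\cdot(\zeta_\ell-r_\ell v)\,e_v,\\
 D_ae_v&=-\zeta_{\ell a}e_v,&\overline{D_a}e_v&=(2r_\ell v_a-\zeta_{\ell a})\,e_v .
\end{align*}
Let $\gamma=\sum_{a\ge1}\zeta_{\ell a}\overline{F_a}$. The left column gives $V_\ell F_b=-\gamma F_b$ for every $b$. The right column gives $\overline{D_0}e_v+\sum_{a\ge1}v_a\overline{D_a}e_v=(\zeta_\ell\cdot v)e_v$. Integrating this against $g$ and conjugating, we get $\Div V_\ell=\sum_aD_a\overline{F_a}=\gamma$. Hence
\[
 \Div(F_bV_\ell)=0\qquad(0\le b\le n-1).
\]
For a smooth real function $\varphi$ we have $\overline{V_\ell}\varphi=\sum_bF_b\overline{D_b}\varphi$, and so
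\[
 \Div\bigl((\overline{V_\ell}\varphi)V_\ell\bigr)=\sum_{a,b}\overline{F_a}F_b\,D_a\overline{D_b}\varphi
 =D^2\varphi(V_\ell,\overline{V_\ell})-i\beta(\overline F,F)\cdot\nabla_{\bx}\varphi .
\]
On the right, the first term is real and the second is purely imaginary. Define $\cL\varphi=\sum_\ell D^2\varphi(V_\ell,\overline{V_\ell})$. Taking real parts and integrating by parts, we obtain
\begin{equation}\label{eq:sym}
 \int\varphi'\,\cL\varphi=-\operatorname{Re}\sum_\ell\int(V_\ell\varphi')\,\overline{V_\ell\varphi}=\int\varphi\,\cL\varphi' .
\end{equation}
This is valid for real $\varphi,\varphi'$ with derivatives of polynomial growth, if one of them vanishes for large $(t,r)$.

\step{Step 2: positivity.}
Let $\psi=(\psi_1,\psi_2)\in\C^{2n}$. The formula for $\Theta$ gives
\[
 D\Theta\,V_1=(i\psi_1,\psi_1,\psi_2)=M_1\psi,\qquad
 D\Theta\,V_2=(i\psi_2,-\psi_2,\psi_1)=M_2\psi,
\]
and $D^2\Theta(V_1,\overline{V_1})=(0,\beta(\overline F,F),0)=-D^2\Theta(V_2,\overline{V_2})$. The first-order terms in the chain rule therefore cancel, and
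\[
 \cL(U\circ\Theta)=\psi^*H(U)\psi\ge0 .
\]
Let $\chi\in C_c^\infty(\R^3)$ be nonnegative, and view it as a function of $Z_0$. The zeroth coordinate of $\psi_\ell$ is $2r_\ell\overline{F_0}$, so the same identity and (H2) give
\[
 \cL(\chi\circ\Theta)=4|r|^2|F_0|^2(\Delta\chi)(t,r^2).
\]
The map $r\mapsto r^2$ is two-to-one with Jacobian $4|r|^2$. Thus, by \eqref{eq:sym},
\[
 2\int_{\R^3}I_U\,\Delta\chi=\int(U\circ\Theta)\,\cL(\chi\circ\Theta)=\int(\chi\circ\Theta)\,\cL(U\circ\Theta)\ge0 .\qedhere
\]
\end{proof}

For $\tau\ne0$, write $s=|\tau|$ and $P=(\tau/s)(y+iy')$ with $y,y'\in\R^{n-1}$. The substitution $P=r\zeta$ gives $I_U(z)=\int U(z,X)\mu(z,X)\,dX$, where
\begin{equation}\label{eq:mu}
 \mu=s^{1-n}e^{-|y'|^2/s}\Bigl|\int e^{i(x\cdot v-t|v|^2/2)}e^{-|y-sv|^2/(2s)}g(v)\,dv\Bigr|^2 .
\end{equation}
We also let $G(t,x)=\int e^{i(x\cdot v-t|v|^2/2)}g(v)\,dv$, which is an entire function on $\C^n$.

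\begin{lemma}[Size of the density]\label{lem:size}
Suppose that $g$ is supported in $\{|v|\le3\}$ and that $\|\partial^\alpha g\|_\infty\lesssim_\alpha L^{|\alpha|/2}$ for all $\alpha$.
\begin{itemize}
\item[(a)] For $\bx=(t,x)\in\R^n$, we have $|G(t-2i,x)|^2\lesssim\int_{|Z-(\bx,0,0)|<4}\mu\,dZ$.
\item[(b)] For $|z|\le11L$, we have $I_{|Z|^2}(z)\lesssim L^2$.
\item[(c)] If $|t|\le L\le s\le3L$, then $\mu(z,X)\lesssim\prod_{a=1}^{n-1}\nu(Z_a)$, where
\[
 \nu(Z_a)=L^{-1}\omega_{\R z,\sqrt L}(Z_a)\,(1+|Z_a|/L)^{-4}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(a) Expanding the square $|y-sv|^2$ in \eqref{eq:mu} gives
\[
 \mu=s^{1-n}e^{-|P|^2/s}|G(t-is,x-iy)|^2 .
\]
Apply the sub-mean value inequality to $|G|^2$ on the unit ball of $\C^n$ centered at $(t-2i,x)$. On this ball $1<s<3$ and $|y|<1$. Then integrate over $\arg\tau$ and over $|y'|<1$. The resulting points $Z$ are within distance $\sqrt{12}$ of $(\bx,0,0)$, and on them the factor $s^{1-n}e^{-|P|^2/s}$ is comparable to $1$.

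(b) We have $|\Theta|^2=|z|^2+|x|^2+s|\zeta|^2$. By Plancherel's theorem in $x$, which turns the factor $x$ into a derivative in $v$,
\[
 I_{|Z|^2}(z)\lesssim\int_{|v|\le3}\int\bigl(|z|^2+L+s|\zeta-rv|^2\bigr)e^{-|\zeta-rv|^2}\,d\zeta\,dv\lesssim L^2 .
\]

(c) Put $w=y/s$ and substitute $v=w+\xi/\sqrt s$ in \eqref{eq:mu}. Then
\[
 \mu=s^{2(1-n)}e^{-|y'|^2/s}\Bigl|\int e^{i(x-tw)\cdot\xi/\sqrt s}\,b(\xi)\,d\xi\Bigr|^2,
\]
where $b(\xi)=e^{-(1+it/s)|\xi|^2/2}g(w+\xi/\sqrt s)$. We have $|t|\le s$ and $s\ge L$, and $|w|\le3+|\xi|$ on the support of $b$. Hence $\|\partial^\alpha b\|_1\lesssim_{\alpha,N}(1+|w|)^{-N}$ for all $\alpha$ and $N$. Since $Z_a-w_az=(x_a-tw_a,\,iy_a'\tau/s)$, integration by parts gives
\[
 \mu\lesssim\prod_{a=1}^{n-1}L^{-2}(1+|w_a|)^{-4}\bigl(1+|Z_a-w_az|/\sqrt L\bigr)^{-7}.
\]
To finish, note that $\dist(Z_a,\R z)\le|Z_a-w_az|$ and
\[
 1+|Z_a|/L\lesssim(1+|w_a|)\bigl(1+|Z_a-w_az|/\sqrt L\bigr).\qedhere
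\]
\end{proof}

\section{An obstacle problem}\label{sec:obstacle}
The following proposition supplies the barrier. It is the only nonlinear step of the argument.

\begin{proposition}\label{prop:obstacle}
Let $\phi\le0$ be a smooth function on $\T$ with $|\{\phi<0\}|\le2^{-n}L^{3n}$, and let
\[
 \eps>L^{-3}\|D^2\phi\|_{L^n(\T)} .
\]
Then there is a continuous periodic function $u\le\phi$ such that $u+\eps|Z|^2$ is psh and $\max u=0$.
\end{proposition}
\begin{proof}
Let $\cA$ be the set of continuous periodic functions $w\le\phi$ for which $w+\eps|Z|^2$ is psh. It contains the constant $\min\phi$. Define
\[
 u=\sup_{w\in\cA}w,\qquad U=u+\eps|Z|^2 .
\]
A translate of $|Z|^2$ differs from $|Z|^2$ by an affine function, so the psh condition in the definition of $\cA$ is invariant under translations of $w$.

\step{Step 1: regularity.}
Let $C$ bound $|\nabla\phi|$ and $|D^2\phi|$. If $w\in\cA$ and $h\in\R^{3n}$, then $w(\cdot+h)-C|h|\in\cA$. Hence $u$ is Lipschitz. Since $\cA$ is closed under finite maxima and $\T$ is compact, $u$ is a uniform limit of elements of $\cA$. Thus $u\in\cA$. It follows that
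\[
 \tfrac12\bigl(u(\cdot+h)+u(\cdot-h)-C|h|^2\bigr)\in\cA ,
\]
so this function is at most $u$. Letting $h\to0$ gives $D^2u\le CI_{3n}$ in the sense of distributions. On the other hand, $\Delta u\ge-6n\eps$ by (H2). The matrix $CI_{3n}-D^2u$ is therefore nonnegative with bounded trace, and so $\nabla u$ is Lipschitz. By Rademacher's theorem, at almost every point $u$ has a second-order Taylor expansion and $H(U)\ge0$. Call such points \emph{regular}.

\step{Step 2: points where $u<\phi$.}
We claim that $\det H(U)=0$ at each regular point $Z'$ with $u(Z')<\phi(Z')$. Otherwise $H(U)$ is positive definite at $Z'$. Let $T$ be the second-order Taylor polynomial of $u$ at $Z'$, and put
\[
 T'=T+\gamma\rho^2-2\gamma|Z-Z'|^2 .
\]
Fix $\gamma>0$ so small that $T'+\eps|Z|^2$ is psh; this does not depend on $\rho$. For small $\rho>0$ we have $T'<\phi$ on $B(Z',\rho)$. We also have $T'<u$ near the boundary of this ball, because $u-T=o(\rho^2)$ there. Replace $u$ by $\max\{u,T'\}$ on the ball, and do the same on its periodic copies. This gives an element of $\cA$ that exceeds $u$ at $Z'$, which is impossible.

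\step{Step 3: conclusion.}
At a regular point where $u=\phi$, we have $D^2u\le D^2\phi$. By (H1), at such a point
\[
 0\le H(U)\le(6\eps+3|D^2\phi|)I_{2n},\qquad\text{so}\qquad
 |\det H(U)|^{1/2}\le(6\eps+3|D^2\phi|)^n .
\]
Suppose that $u<0$ everywhere. Then $\{u=\phi\}\subset\{\phi<0\}$. Lemma~\ref{lem:pf}, Step~2 and Minkowski's inequality give
\[
 6\eps L^3\le\Bigl(\int_{\{\phi<0\}}(6\eps+3|D^2\phi|)^n\Bigr)^{1/n}\le3\eps L^3+3\|D^2\phi\|_{L^n(\T)} .
\]
This contradicts the choice of $\eps$. Hence $\max u=0$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
Throughout this section, $p_c=2n/(n-1)$.

\subsection{The local estimate}
The main case of the next proposition is $q=\infty$. Large finite $q$ costs nothing extra and will be convenient in Section~\ref{sec:global}.

\begin{proposition}\label{prop:local}
Let $R\ge2$ and $1\le q\le\infty$, and let $f$ be supported in $\{|\xi|\le2\}$. Then
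\[
 \|Ef\|_{L^{p_c}(B_R)}\lesssim(\log R)^{n/2}R^{n^2/q}\|f\|_q .
\]
\end{proposition}
\begin{proof}
We may assume that $R$ is large and that $R^{n^2/q}\|f\|_q=1$.

\step{Step 1: smoothing and duality.}
Put $\rho=R^{-n-1}$ and $L=\rho^{-2}$. Let $\tilde f$ be the convolution of $f$ with a smooth probability density adapted to $B(0,\rho)$. For a point of $B_R$, the phase in the definition of $E$ is $O(R)$-Lipschitz on $\{|\xi|\le3\}$. Hence
\[
 |E\tilde f-Ef|\lesssim R\rho\|f\|_1\lesssim R^{-n}\quad\text{on }B_R ,
\]
and it suffices to estimate $E\tilde f$. By H\"older's inequality,
\[
 \|\partial^\alpha\tilde f\|_\infty\lesssim_\alpha\rho^{-|\alpha|-(n-1)/q}\|f\|_q\le L^{|\alpha|/2}.
\]
Thus $g(v)=e^{|v|^2}\tilde f(v)$ satisfies the hypotheses of Lemma~\ref{lem:size}. We use the notation of Section~\ref{sec:wave} for this $g$, and note that $G(t-2i,x)=E\tilde f(x,-t/2)$. The exponent dual to $p_c/2$ is $n$. It is therefore enough to prove that
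\begin{equation}\label{eq:goal}
 \int W(\bx)\,|G(t-2i,x)|^2\,d\bx\lesssim(\log L)^n
\end{equation}
for every $W\ge0$ supported in $B_{2R}$ with $\|W\|_n=1$.

\step{Step 2: the barrier.}
Fix a smooth function $\chi\ge0$ on $\R^{3n}$, supported in $B(0,5)$ and equal to $1$ on $B(0,4)$. Put
\[
 \phi_0(Z)=-\int W(\bx)\,\chi\bigl(Z-(\bx,0,0)\bigr)\,d\bx .
\]
This function is supported where $|Z^0|\le2R+5$ and $|(Z^1,Z^2)|\le5$, a set of measure $O(R^n)$. Young's inequality in $Z^0$ gives $\|D^2\phi_0\|_n\lesssim1$. Proposition~\ref{prop:obstacle} therefore applies to the periodization of $\phi_0$, with $\eps=CL^{-3}$ for a constant $C$ depending only on $n$ and $\chi$. We obtain a continuous periodic function $u\le\phi_0\le0$ and a point $Z^*=(z^*,X^*)$ such that $u+\eps|Z|^2$ is psh and $u(Z^*)=0$. By periodicity, we may assume that
\[
 z^*\in[0,L]\times[L,2L]\times[0,L],\qquad X^*\in[0,L]^{3(n-1)} .
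\]
In particular $|z^*|<3L$, and Lemma~\ref{lem:size}(c) applies at $z^*$.

\step{Step 3: from the $t$-axis to $z^*$.}
Let $J=I_{-u}\ge0$ and $m=\eps I_{|Z|^2}$. By Lemma~\ref{lem:sub}, $J-m$ is superharmonic. By Lemma~\ref{lem:size}(b), $0\le m\lesssim1/L$ on $B(z^*,8L)$. Now apply Lemma~\ref{lem:size}(a), and then Lemma~\ref{lem:harnack} with $\Lambda$ the $t$-axis and $\sigma=1$:
\begin{equation}\label{eq:base}
\begin{aligned}
 \int W(\bx)\,|G(t-2i,x)|^2\,d\bx&\lesssim\int(-\phi_0)\,\mu\,dZ
 \le\int_{|t|\le2R+5,\ |\tau|\le5}J(z)\,dz\\
 &\lesssim L\log L\,\bigl(J(z^*)+L^{-1}\bigr).
\end{aligned}
\end{equation}

\step{Step 4: the value at $z^*$.}
Let $\nu$ be the weight of Lemma~\ref{lem:size}(c) for $z=z^*$. By \eqref{eq:omega}, $\int_{\R^3}\nu\lesssim1$. Fix $a\ge1$ and all variables other than $Z_a$, and let $h(Z_a)=-u(Z)$. Then $h\ge0$ is periodic, and $h-\eps|Z_a-z'|^2$ is superharmonic for every $z'\in\R^3$.

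The balls $B(Z_a^*+Lk,4L)$, $k\in\mathbb Z^3$, cover $\R^3$. On the $k$th ball we have $(1+|Z_a|/L)^{-4}\lesssim(1+|k|)^{-4}$, and $h$ takes the value $h(Z_a^*)$ at the center. Apply Lemma~\ref{lem:harnack} on each ball, with $\kappa=64\eps L^2\lesssim L^{-1}$, and sum over $k$. This gives
\[
 \int_{\R^3}h\,\nu\lesssim\log L\,\bigl(h(Z_a^*)+L^{-1}\bigr).
\]
Using this for $a=1,\dots,n-1$ in turn, we obtain
\begin{align*}
 J(z^*)&\lesssim\int\bigl(-u(z^*,X)\bigr)\prod_{a=1}^{n-1}\nu(Z_a)\,dX\\
 &\lesssim(\log L)^{n-1}\bigl(-u(Z^*)+L^{-1}\bigr)=\frac{(\log L)^{n-1}}L .
\end{align*}
Together with \eqref{eq:base}, this proves \eqref{eq:goal}.
\end{proof}

\subsection{From the local estimate to linear restriction}\label{sec:global}
It remains to lower the exponent on $f$ and to remove the loss in $R$.

\step{Step 1: random translations.}
Let $S\subset B^{n-1}$ have positive measure and let $|f|\le\mathbf 1_S$. Put $K=\lceil|B^{n-1}|/|S|\rceil$. Choose $v_1,\dots,v_K$ uniformly from $B^{n-1}$ and choose uniformly random signs, all independently. Let
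\[
 f^\sharp=\sum_{j=1}^K\pm f(\cdot-v_j).
\]
This function is supported in $\{|\xi|\le2\}$. At each point, $|f^\sharp|$ is bounded by a binomial random variable with mean at most $2$. Hence $\mathbb E\|f^\sharp\|_q^q\lesssim_q1$ for every finite $q$.

We have $|E[f(\cdot-v)](x',x_n)|=|Ef(x'+2x_nv,x_n)|$. For $|v|\le1$, this shear preserves measure and maps $B_{3R}$ onto a set that contains $B_R$. Also, since $p_c\ge2$, any complex numbers $c_j$ satisfy
\[
 \mathbb E\Bigl|\sum_j\pm c_j\Bigr|^{p_c}\ge\Bigl(\sum_j|c_j|^2\Bigr)^{p_c/2}\ge\sum_j|c_j|^{p_c}.
\]
Thus, for $p_c\le q<\infty$, Proposition~\ref{prop:local} gives
\[
 K\,\|Ef\|_{L^{p_c}(B_R)}^{p_c}\le\mathbb E\|Ef^\sharp\|_{L^{p_c}(B_{3R})}^{p_c}
 \lesssim_q\bigl((\log R)^{n/2}R^{n^2/q}\bigr)^{p_c}.
\]
Taking $q$ large, we find that for every $\eta>0$,
\begin{equation}\label{eq:restricted}
 \|Ef\|_{L^{p_c}(B_R)}\lesssim_\eta R^\eta|S|^{1/p_c}\qquad\text{whenever }|f|\le\mathbf 1_S .
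\end{equation}

\step{Step 2: conclusion.}
Given $p>p_c$, choose $p_0$ with $p_c<p_0<p$. Apply the Marcinkiewicz interpolation theorem, in its restricted-type form, to \eqref{eq:restricted} and the trivial bound $\|Ef\|_\infty\lesssim\|f\|_\infty$. It gives
\[
 \|Ef\|_{L^{p_0}(B_R)}\lesssim_{\eta,p_0}R^\eta\|f\|_{p_0}
\]
for all $\eta>0$ and all $f\in L^{p_0}(B^{n-1})$. Lemma~\ref{lem:removal} now yields \eqref{eq:main}, and Theorem~\ref{thm:main} is proved. \qed

\end{document}
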